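\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\def\bQ{\mathbf{Q}} \def\bZ{\mathbf{Z}} \def\bF{\mathbf{F}} \def\bR{\mathbf{R}}
\def\bC{\mathbf{C}} \def\bA{\mathbf{A}} \def\bD{\mathbf{D}}
\def\cO{\mathcal{O}} \def\cK{\mathcal{K}} \def\cM{\mathcal{M}} \def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}} \def\cW{\mathcal{W}} \def\cV{\mathcal{V}}
\def\fX{\mathfrak{X}} \def\fM{\mathfrak{M}} \def\rH{\mathrm{H}}
\def\et{\text{\rm\'et}} \def\fl{\mathrm{fl}} \def\crys{\mathrm{crys}}
\DeclareMathOperator\Hom{Hom} \DeclareMathOperator\End{End}
\DeclareMathOperator\Gal{Gal} \DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Cl{Cl} \DeclareMathOperator\GSpin{GSpin}
\DeclareMathOperator\SO{SO} \DeclareMathOperator\art{art}
\DeclareMathOperator\Nrd{Nrd} \DeclareMathOperator\Nm{Nm}
\DeclareMathOperator\Ext{Ext}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
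\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem*{question*}{Question}

\begin{document}

\title{K3 surfaces of every height over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the groupoid of all K3 surfaces over a finite field by linear algebra data. The description holds in every characteristic and needs no hypothesis on semi-stable reduction. It extends Taelman's conditional description of the ordinary K3 surfaces.

In finite height the objects are K3 lattices with a Frobenius endomorphism and a Weyl chamber. Over a prime field the morphisms are isometries. In general they are twisted by an explicit cocycle from class field theory.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Statement of the main results}
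Let $q=p^a$. Taelman \cite{Ta} attaches to an ordinary K3 surface over $\bF_q$ a lattice $M$, an endomorphism $F$ and a cone $\cK$. This functor is fully faithful by work of Nygaard \cite{Ny} and Yu \cite{Yu}, and Taelman determines its image assuming a strong form of potential semi-stable reduction. We treat K3 surfaces of all heights, without that assumption.

Let $k$ be an algebraic closure of $\bF_q$. Put $W=W(k)$ and $K=W[\frac1p]$, with Frobenius $\sigma$. Fix an embedding $\iota\colon\bar K\to\bC$. It makes $\bar\bQ\subset\bar K$ a subfield of $\bC$, and we write $c$ or a bar for complex conjugation.

A \emph{Frobenius number of height $h$} is a $\pi\in\bar\bQ$ such that
\begin{enumerate}
\item $E=\bQ(\pi)$ is a CM field and $\pi\bar\pi=1$;
\item $\pi$ is a unit outside $v$ and $\bar v$, where $v$ is the place induced by $\bar K$;
\item $v(\pi)=v(q)/h$, and $e:=h/[E_v:\bQ_p]$ is an integer.
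\end{enumerate}
Fix a set $\Pi$ of representatives for the $\Gal(\bar K/K)$-orbits of Frobenius numbers.

For each $\pi\in\Pi$ we choose an auxiliary field. Let $E_0$ be the maximal real subfield of $E$, and $v_0$ its place below $v$. Let $\Sigma$ be the set of places $u\ne v_0$ of $E_0$ that divide $p$, or the discriminant of the minimal polynomial of $\pi$, or its resultant with a cyclotomic polynomial of degree at most $22$. By \cite[Ch.~X, Thm.~5]{AT} there is a totally real cyclic extension $L_0/E_0$ of degree $e$ which is split at $\Sigma$ and has local degree $e$ at $v_0$. Put $L=L_0E\subset\bar\bQ$, and let $w$ be its unique place above $v$. If $e=1$ then $L=E$.

A \emph{triple of type $\pi$} consists of $(M,F,\cK)$, together with the action of $L$ in (M2), subject to the following conditions.
\begin{enumerate}
\item[(M1)] $M$ is an even unimodular lattice of signature $(3,19)$, and $F$ is an endomorphism of $M$ with $\langle Fx,Fy\rangle=q^2\langle x,y\rangle$.
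\item[(M2)] $M\otimes\bQ$ is an $F$-stable orthogonal sum $N_\bQ\oplus T$. On $N_\bQ$ the map $F/q$ has finite order. The space $T$ is a one-dimensional $L$-vector space on which $F/q$ acts as $\pi$, and $\langle bx,y\rangle=\langle x,\bar by\rangle$ for $b\in L$.
\item[(M3)] The plane in $T\otimes\bR$ belonging to the inclusion $L\subset\bC$ is positive definite, and its orthogonal complement in $T\otimes\bR$ is negative definite.
\item[(M4)] $M\otimes\bZ_p=M^-\oplus M^0\oplus M^+$, where $M^+$ is an $\cO_w$-lattice in $T_w$, $M^-$ is an $\cO_{\bar w}$-lattice in $T_{\bar w}$, and $M^0$ is orthogonal to both. Moreover $FM^0=qM^0$.
\item[(M5)] $\cK$ is a chamber of $N:=M\cap N_\bQ$, and $F\cK=\cK$.
\end{enumerate}
A \emph{chamber} is a connected component of the set of $x\in N\otimes\bR$ of positive square that are orthogonal to no $(-2)$-class of $N$.

To define morphisms, let $\cW$ be the group of automorphisms of $\bar K$ inducing an integral power of $\sigma$ on $K$, and let $\cW_E$ be the subgroup fixing $E$. Normalize the Artin map of $L$ so that uniformizers go to geometric Frobenius elements. For $\tau\in\cW_E$ there is a finite id\`ele $f_\tau$ of $L$, unique modulo $L^\times$, with
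\[
\art(f_\tau)=\tau^{-1}c\,\tau c\quad\text{in }\Gal(L^{\rm ab}/L),\qquad f_\tau\bar f_\tau\in L^\times .
\]
It is a quotient of two of Tate's cocycles, see Lemma~\ref{lem:tate}. Let $\bA$ be the ring of finite ad\`eles of $L$ away from $w$ and $\bar w$. A \emph{twisted map} between $L$-lines $T$ and $T'$ is a map $T\otimes_L\bA\to T'\otimes_L\bA$ which is a finite sum of maps
\[
x\mapsto u(f_\tau x),\qquad \tau\in\cW_E,\quad u\colon T\to T'\ \text{a $\tau$-semilinear map}.
\]
Its $e$-th exterior power over $E$ comes from an $E$-linear map $\bigwedge^eT\to\bigwedge^eT'$, which we call its determinant (Lemma~\ref{lem:twisted}).

A \emph{morphism} $(M,F,\cK)\to(M',F',\cK')$ of triples of type $\pi$ is a pair $g=(g_N,g_T)$ such that
\begin{enumerate}
\item $g_N\colon N\to N'$ is an isometry commuting with $F$, and $g_N\cK=\cK'$;
\item $g_T$ is a twisted map from $T$ to $T'$ and an isometry;
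\item $g(M\otimes\bZ_\ell)=M'\otimes\bZ_\ell$ for all $\ell\ne p$, and $gM^0=M'^0$;
\item $\det g_T$ maps $\bigwedge^e_{\cO_v}M^+$ onto $\bigwedge^e_{\cO_v}M'^+$.
\end{enumerate}

A triple defines a complex K3 surface $Y$ with $\rH^2(Y,\bZ(1))=M$ and ample cone $\cK$, whose period is the line in $T\otimes\bC$ on which $L$ acts through $L\subset\bC$.

\begin{bigthm}\label{thm:A}
Reduction of $Y$ modulo $p$ defines an equivalence between
\begin{enumerate}
\item the disjoint union over $\pi\in\Pi$ of the groupoids of triples of type $\pi$, and
\item the groupoid of K3 surfaces of finite height over $\bF_q$.
\end{enumerate}
The surface attached to $(M,F,\cK)$ has height $h$, geometric Picard lattice $N$ and ample cone $\cK$. For $\ell\neq p$ its cohomology $\rH^2_\et(-,\bZ_\ell(1))$ is $M\otimes\bZ_\ell$, with geometric Frobenius $F/q$.
\end{bigthm}

If $e=1$, then twisted maps are just $E$-linear maps. This is the case if $h=1$. It is also the case if $q=p$, since $E_v$ then has ramification index at least $h$.

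\begin{corollary*}
The K3 surfaces of finite height over $\bF_p$, and the ordinary K3 surfaces over any $\bF_q$, form a groupoid equivalent to that of the corresponding triples $(M,F,\cK)$, with the isometries $M\to M'$ respecting $F$ and $\cK$ as morphisms.
\end{corollary*}

For $h=1$ our functor is inverse to Taelman's, by \cite[Thm.~C]{Ta}. Condition (M3), which depends on $\iota$, is not among his conditions, but it is needed for $M$ to be the period of a K3 surface. Brandhorst and Takada \cite{BT} have noted that its consequence ``$N$ is hyperbolic'' must be imposed.

The remaining K3 surfaces are the supersingular ones. Consider quadruples $(N,H,F,\cK)$ as follows.
\begin{enumerate}
\item[(S1)] $N$ is an even lattice of signature $(1,21)$, isometric to the K3 lattice over $\bZ_\ell$ for all $\ell\ne p$.
\item[(S2)] $H\subset N\otimes K$ is an even self-dual $W$-lattice with $H\cap(N\otimes\bQ_p)=N\otimes\bZ_p$, and $(H+\sigma H)/H$ has length $1$.
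\item[(S3)] $F/q$ is an isometry of $N$ of finite order with $(F/q)H=\sigma^aH$, and $\cK$ is a chamber with $F\cK=\cK$.
\end{enumerate}

\begin{bigthm}\label{thm:B}
Taking the geometric Picard lattice, crystalline cohomology, Frobenius and ample cone gives an equivalence from the groupoid of supersingular K3 surfaces over $\bF_q$ to the groupoid of quadruples satisfying \textup{(S1)--(S3)} and their isomorphisms.
\end{bigthm}

Up to descent, Theorem~\ref{thm:B} is the crystalline Torelli theorem of Ogus \cite{Og2}; see \cite{BrL} and \cite{RS} for $p=3$ and $p=2$. We prove it uniformly in $p$, since its existence part is needed for Theorem~\ref{thm:A}. Our main contribution is Theorem~\ref{thm:A}.

The closest earlier results for $h>1$ concern lifts and isogenies. Nygaard and Ogus \cite{NO} constructed quasi-canonical lifts, and Ito, Ito and Koshikawa \cite{IIK} constructed CM lifts. For $p\ge5$, Yang \cite{Ya} and Bragg and Yang \cite{BY} proved existence and Torelli theorems for isogenies. Kisin \cite{Ki2} describes isogeny classes on the ambient Shimura varieties up to an undetermined twist. The Corollary is an analogue of the theorem of Centeleghe and Stix \cite{CS} on abelian varieties over $\bF_p$.

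\subsection*{About the proofs}
The functor of Theorem~\ref{thm:A} exists thanks to the following result. Let $\cO$ be the valuation ring of $\bar K$.

\begin{bigthm}\label{thm:C}
The surface $Y$ attached to a triple has a smooth projective model over $\cO$. Its special fibre has height $h$, and has the same Picard lattice and ample cone as $Y$.
\end{bigthm}

The strategy is that of Bragg and Yang \cite{BY}: good reduction is an open condition on a Shimura variety, and moduli of twisted sheaves show that it is stable under Hecke operators. They conclude using the Hecke orbit conjecture (see \cite{MST,DH}), for $p$ odd and degree prime to $p$. We need only one supersingular point in the closure of a Hecke orbit, as in Chai's work \cite{Ch}. We find it by comparing the monodromy at the boundary with the order of a Hasse invariant. Brauer classes of order $p$ then deal with the supersingular points, following the idea of Bragg and Lieblich \cite{BrL}, and with degrees divisible by $p$.

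If $e>1$, then a K3 surface has many CM lifts, and isomorphisms need not lift. We show that every isogeny between reductions is a linear combination of Frobenius isogenies followed by Hodge morphisms. The main theorem of complex multiplication over $\bQ$ identifies these with the twisted maps. Essential surjectivity follows by embedding $L$ in the endomorphism algebra of a given surface and lifting the resulting torus by \cite{IIK}.

\subsection*{A question}
Theorem~\ref{thm:A} leaves open whether the twisting can be avoided.

\begin{question*}
For $e>1$, is there a functor from the K3 surfaces of type $\pi$ to lattices with Frobenius which recovers $\ell$-adic cohomology for all $\ell\ne p$?
\end{question*}

\section{Lattices with complex multiplication}

We put $Q(x)=\langle x,x\rangle/2$. A \emph{Hodge lattice} is a lattice with Hodge structure isomorphic to $\rH^2(Y,\bZ(1))$ for a projective K3 surface $Y$. Models over $\cO$, and Galois representations, are understood to be defined over a sufficiently large finite extension of $K$.

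For a crystalline $\bZ_p$-lattice $\Lambda$, let $\bD(\Lambda)\subset D_\crys(\Lambda[\frac1p])$ be the $W$-lattice given by its Breuil--Kisin module, and let $\Phi$ be the Frobenius. This is a tensor functor. If $Y$ has good reduction $X$, then $\bD(\rH^2_\et(Y,\bZ_p(1)))=\rH^2_\crys(X/W)$ by \cite[Thm.~14.6]{BMS1}, and $\Phi$ is the crystalline Frobenius divided by $p$. We freely use the Tate conjecture for K3 surfaces over finite fields \cite{MP,KMP,IIK}, and the fact that $\Pic X$ is saturated in crystalline cohomology \cite{Og1}.

\subsection{Twisted maps}

\begin{lemma}\label{lem:twisted}
Twisted maps are closed under composition. Those from $T$ to $T'$ form an $E$-vector space of dimension $e^2$, which gives $\Hom_E(T\otimes\bQ_\ell,T'\otimes\bQ_\ell)$ after tensoring with $\bQ_\ell$, for $\ell\neq p$. The $L$-linear ones are the elements of $\Hom_L(T,T')$.
\end{lemma}

\begin{proof}
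Modulo $L^\times$ we have $f_{\tau'\tau}=\tau^{-1}(f_{\tau'})f_\tau$. If $\tau$ fixes $L$, it acts on $L^{\rm ab}$ as $\art(s)$ for some $s\in L_w^\times$, and $f_\tau=\bar s/s$. In both cases the right hand side satisfies the defining conditions.

The first identity gives closure under composition. Together they show that the $L$-line of maps $u(f_\tau\,\cdot)$ depends only on $\tau|_L$. Every element of $\Gal(L/E)=\Gal(L_w/E_v)$ occurs. Since $\Hom_E(T,T')$ is the direct sum of the spaces of semilinear maps, the lemma follows.
\end{proof}

So the twisted endomorphisms of $T$ form a central simple $E$-algebra $D$ of degree $e$. Every twisted map is $u\circ\delta$ with $u\colon T\to T'$ an $L$-linear isomorphism and $\delta\in D$. Its determinant is $\det(u)\Nrd(\delta)$.

\subsection{Galois conjugates and crystals}
An \emph{$L$-structure} on a Hodge lattice $M$ is an orthogonal decomposition $M\otimes\bQ=N_\bQ\oplus T$, where $T$ is an $L$-line with $\langle bx,y\rangle=\langle x,\bar by\rangle$, such that $M^{1,-1}$ is the line in $T\otimes\bC$ on which $L$ acts through $L\subset\bC$. It is \emph{split} if $M\otimes\bZ_p$ decomposes as in (M4). The corresponding surface $Y$ has complex multiplication, so it is defined over $\bar\bQ$.

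\begin{lemma}\label{lem:tate}
For $\tau\in\cW_E$ there is an $L$-linear isomorphism $\alpha_\tau\colon T(Y)\to T(\tau Y)$ with $\alpha_\tau(f_\tau x)=\tau x$ for all $x\in T\otimes\bA_f$.
\end{lemma}

\begin{proof}
Choose a CM type $\Theta$ of $L$ containing the inclusion, and let $\Theta'$ be obtained by replacing the inclusion by its conjugate. For abelian varieties $B,B'$ of these types we have $T\cong\Hom_L(\rH_1(B),\rH_1(B'))$ as Hodge structures. By the Kuga--Satake construction and Deligne's theorem \cite{De}, this isomorphism is compatible with conjugation by $\tau$.

By the theorem of Tate and Deligne \cite[\S4]{Mi}, the analogue of the lemma holds for $\rH_1(B)$ with Tate's id\`ele class $f_\Theta(\tau)$. This is the unique class whose Artin symbol is the half transfer $\prod_{\varphi\in\Theta}t_{\tau\varphi}^{-1}\tau t_\varphi$ and whose product with its conjugate is the cyclotomic character. Here the $t_\varphi$ are extensions of the embeddings $\varphi$ with $t_{c\varphi}=ct_\varphi$. The quotient of the half transfers for $\Theta'$ and $\Theta$ is $\tau^{-1}c\tau c$, so $f_{\Theta'}(\tau)/f_\Theta(\tau)=f_\tau$.
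\end{proof}

\begin{lemma}\label{lem:crystal}
Let $M$ have a split $L$-structure. Then
\[
\bD(M\otimes\bZ_p)=H^-\oplus(M^0\otimes W)\oplus H^+,\qquad H^\pm=\bD(M^\pm),
\]
and $H^+[\frac1p]$ is simple of slope $1/h$. Its $\Phi$-stable lattices are the $\Phi^nH^+$. Such a lattice $H_1$ comes from an $\cO_w$-lattice in $T_w$ if and only if $\cO_w$ acts on the line $\ker(\Phi\mid H_1/pH_1)$ through the reduction map $\cO_w\to k$.
\end{lemma}

\begin{proof}
The representation is potentially crystalline, since the Kuga--Satake variety has complex multiplication. By Lemma~\ref{lem:tate}, an element of a small inertia group acts on $T\otimes\bA_f$ as $\zeta\bar s/s$, with $s\in\cO_w^\times$ and $\zeta\in L^\times$. Here $\zeta$ is a unit with $\zeta\bar\zeta=1$, so it is a root of unity. An open subgroup therefore acts trivially on $M^0$.

The lattice $H^+$ has rank $h$ and Hodge weights $1,0,\dots,0$, and it carries an action of $L_w$ up to isogeny. So it is isoclinic of slope $1/h$, and it is the Dieudonn\'e module of a one-dimensional formal group. This gives the list of stable lattices.

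For $H_1=H^+$ the line in the statement is the reduction of the Hodge line, on which $\cO_w$ acts through $L\subset\bar K$. For $\Phi^nH^+$ the character is raised to the power $p^n$. It is unchanged exactly when the residue degree of $w$ divides $n$, that is, when $\Phi^nH^+$ is an $L_w^\times$-multiple of $H^+$.
\end{proof}

\section{The period map}

\subsection{Integral models}
Fix $d>0$. Let $\xi$ be a primitive vector with $Q(\xi)=d$ in the K3 lattice $M$, and let $P=\xi^\perp$. Following \cite[\S2.1]{IIK} we embed $P$ in a lattice $\tilde M$ of signature $(2,20)$ that is self-dual at $p$, by enlarging the summand $\langle-2d\rangle$ of $P$ to $-\left(\begin{smallmatrix}2d&1\\1&2p\end{smallmatrix}\right)$. The complement of $P$ is spanned by a vector $\lambda$ with $Q(\lambda)=d(1-4dp)$. Sending $\lambda$ to $\sqrt{1-4dp}\,\xi$ identifies $\tilde M\otimes\bZ_p$ with $M\otimes\bZ_p$.

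Let $\cS$ be the smooth model over $\bZ_{(p)}$ of the Shimura variety of $\GSpin(\tilde M)$, with small level away from $p$ \cite{Ki1,KMP}. It carries the Kuga--Satake abelian scheme $A$, whose first homology is $\Cl(\tilde M)$. The algebra $\Cl(\tilde M)$ acts on $A$ on the right. The realizations of $\tilde M$ act on those of $A$ on the left, and an endomorphism is \emph{special} if it lies in them.

Let $\cZ^+$ be the closure of the Shimura variety of $\GSpin(P)$ in the finite $\cS$-scheme of special endomorphisms $\lambda$. Let $\cZ\subset\cZ^+$ be the open subset where the de Rham realization of $\lambda$ is non-zero. If $p^2\nmid d$, then $\cZ=\cZ^+$.

A point $y\in\cZ(\bar K)$ gives a Hodge lattice $M_y$ containing $\xi$. A point $x\in\cZ(k)$ has realizations $M^p_x$ and $H_x$, equal to $M_y\otimes\hat\bZ^p$ and $\bD(M_y\otimes\bZ_p)$ for every lift $y\in\cZ(\cO)$. Let $V_x$ be the pair of rational realizations. Let $N_x\subset V_x$ be the $\bQ$-span of $\xi$ and of the special endomorphisms of $A_x$ orthogonal to $\lambda$.

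Let $\cM$ be the moduli space over $\bZ_{(p)}$ of primitively quasi-polarized K3 surfaces of degree $2d$, with the corresponding level structure. We use three known facts.
\begin{enumerate}
\item[(P1)] The completion of $\cS$ at $x$, as a formal subscheme of the deformation space of $A_x[p^\infty]$, is Faltings' deformation space. It depends only on the group $\GSpin(H_x)$ acting on the Dieudonn\'e module \cite[Prop.~2.3.5]{Ki1}, \cite[\S4]{KMP}.
\item[(P2)] The period map extends to an \'etale map from the smooth locus of $\cM$ to $\cZ$. It identifies the \'etale and crystalline cohomology of a surface with $M_x^p$ and $H_x$, compatibly with lifts \cite[\S5]{MP}, \cite[\S\S5--6]{IIK}.
\item[(P3)] If $x$ is \emph{supersingular}, meaning that $A_x$ is, then $\dim N_x=22$ \cite[Thm.~6.4]{MP}, \cite[App.~A]{KMP}.
\end{enumerate}

\begin{proposition}\label{prop:period}
The period map extends to an open morphism $\kappa\colon\cM\to\cZ$. For $m\in\cM(k)$, every lift of $x=\kappa(m)$ is the image of a lift of $m$. If $m$ is given by a surface $X$, then the cohomology of $X$ is identified with $M_x^p$ and $H_x$, and $\Pic X\otimes\bQ=N_x$.
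\end{proposition}

\begin{proof}
Formally locally, both $\cM$ and $\cZ$ are cut out by one equation in a smooth space of relative dimension $20$. The equation has non-zero linear term unless $\xi$ spans the Hodge line; see \cite[\S2]{Og1} and \cite[\S4.3]{AGHMP}. In the special fibre the locus where $\xi$ spans the Hodge line has zero tangent spaces, because $\xi$ is horizontal and the Kodaira--Spencer map is injective. So this locus is finite, and $\cM$ and $\cZ$ are flat and normal.

Let $m$ be a point of this locus, $U$ an affine \'etale neighbourhood of it, and $\Gamma\subset U\times\cZ^+$ the closure of the graph of the period map. By the N\'eron--Ogg--Shafarevich criterion for $A$, the map $\Gamma\to U$ is proper. A point of $\Gamma$ above $m$ lifts to $\cO$, so its crystal with the class $\xi$ is isomorphic to that of $X$. It therefore lies in the finite subset of $\cZ$ just described. Thus $\Gamma\to U$ is finite and birational, hence an isomorphism.

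The extended map $\kappa$ is quasi-finite between normal spaces of the same dimension. So it is open, and it induces finite injective maps of strictly henselian local rings. This gives the lifting property.

At a singular point we identify the realizations by means of a lift. The result is independent of the lift, since the de Rham comparison is horizontal on the tube of $m$, which is connected by normality. Any line bundle on $X$ lifts together with $\xi$ and an ample bundle \cite{Br}, so $\Pic X\subset N_x$. The Tate conjecture gives equality after tensoring with $\bQ$.
\end{proof}

We write $x=\kappa(X,\xi)$, suppressing the level structure.

\subsection{Isogenies}
An \emph{isogeny} $g\colon x\to x'$ is an isometry $V_x\to V_{x'}$ preserving $\xi$ whose restriction to $\xi^\perp$, extended by $\lambda\mapsto\lambda$, is conjugation by a quasi-isogeny $\tilde g\colon A_x\to A_{x'}$. It is \emph{integral} if it maps $M^p_x$ onto $M^p_{x'}$ and $H_x$ onto $H_{x'}$.

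The commutant in $\End(A_x)\otimes\bQ$ of any one realization of $\tilde M$ is the central simple algebra $\Cl(\tilde M\otimes\bQ)$ acting on the right. So an isogeny is determined by one $\ell$-adic component. By Skolem--Noether we may also take $\tilde g$ to commute with the right action. We will use the following isogenies.
\begin{enumerate}
\item[(a)] A rational Hodge isometry between lifts of $x$ and $x'$ that preserves $\xi$. It induces a Hodge isomorphism of Clifford algebras.
\item[(b)] For $\tau\in\cW$ inducing $\sigma^n$, the map $\theta_\tau\colon x\to\tau x$ given by the relative Frobenius of $A_x$. It is $\tau$ on \'etale realizations and $\tau\Phi^{-n}$ on the crystalline one.
\item[(c)] An isometry of $N_x$ fixing $\xi$, extended by the identity on $N_x^\perp$. It is a product of reflections, each induced by a special endomorphism and the grading of $A_x$.
\item[(d)] For $x,x'$ supersingular, any isometry $N_x\to N_{x'}$ preserving $\xi$. Indeed $A_x$ and $A_{x'}$ are isogenous, and by (P3) we can apply Skolem--Noether to the Clifford algebras of special endomorphisms.
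\end{enumerate}

\begin{proposition}\label{prop:torelli}
Let $g\colon x\to x'$ be an integral isogeny.
\begin{enumerate}
\item If $x$ is in the image of $\kappa$, then so is $x'$.
\item If $x=\kappa(X,\xi)$ and $x'=\kappa(X',\xi')$ with $\xi,\xi'$ ample, then a unique isomorphism $X\to X'$ induces $g$ on \'etale cohomology.
\end{enumerate}
Conversely, every isomorphism $(X,\xi)\to(X',\xi')$ induces an integral isogeny.
\end{proposition}

\begin{proof}
Take $\tilde g$ commuting with the right action. It identifies the Dieudonn\'e modules of $A_x$ and $A_{x'}$ with two lattices stable under both $\Cl(H_x)$ and the right action. These generate the full endomorphism ring, since $H_x$ is self-dual of even rank. So after scaling, $\tilde g$ is an isomorphism on $p$-divisible groups.

Let $y$ be a lift of $x$. By (P1) and Serre--Tate theory there is a lift $y'$ of $x'$ such that $\tilde g$ lifts to $A_y\to A_{y'}$. Hence $g$ is induced by a Hodge isometry $M_y\to M_{y'}$, integral at all primes.

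If $x$ is in the image of $\kappa$, then $y$ is the period of a quasi-polarized K3 surface over $\cO$. Transporting the level structure of $y'$ to this surface gives a point of $\cM(\cO)$ above $y'$. This proves (1).

In case (2), $y$ and $y'$ are periods of lifts of $(X,\xi)$ and $(X',\xi')$. The Torelli theorem gives an isomorphism of the generic fibres, which extends to the models by \cite[Thm.~2]{MM}. It is unique because automorphisms of a K3 surface act faithfully on $\ell$-adic cohomology \cite[Thm.~1.4]{Ke}. For the converse, a lift of $(X,\xi)$ is also a lift of $(X',\xi')$, and (a) applies.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $x=\kappa(X,\xi)$ with $\xi$ ample. The models of $(X,\xi)$ over $\bF_q$ correspond, through their geometric Frobenius, to the isogenies $\gamma\colon x\to x$ with $\gamma M_x^p=M_x^p$ and $\gamma H_x=\Phi^aH_x$. An isomorphism over $k$ descends to the models if and only if it commutes with Frobenius on \'etale cohomology.
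\end{lemma}

\begin{proof}
Let $\tau\in\cW$ induce $\sigma^a$. The conditions say that $\theta_\tau\gamma\colon x\to\tau x$ is integral. By Proposition~\ref{prop:torelli}, such $\gamma$ correspond to isomorphisms $(X,\xi)\to(X,\xi)^{(q)}$. An iterate of such an isomorphism differs from the descent datum of some model over a finite field by an automorphism of $(X,\xi)$, which has finite order. So it defines a continuous, hence effective, descent datum. Its arithmetic Frobenius is $\gamma^{-1}$. The last claim follows from the uniqueness in Proposition~\ref{prop:torelli}.
\end{proof}

\subsection{Hecke orbits}
Put $G=\GSpin(P)$ and fix $\ell\ne p$. The group $G(\bQ_\ell)$ acts on $\cZ$ by finite \'etale correspondences.

\begin{proposition}\label{prop:hecke}
If $p^2\nmid d$, then every non-empty closed subset $Z\subset\cZ_k$ stable under these correspondences contains a supersingular point.
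\end{proposition}

\begin{proof}
We may assume that $Z$ is minimal, and give it the reduced structure. Replacing $A$ by $(A\times A^t)^4$, we get a finite map from $Z$ to a moduli scheme of principally polarized abelian varieties. By minimality it lands in a single Ekedahl--Oort stratum. The canonical filtration of $A[p]$ then gives a nowhere vanishing section $s$ of a positive power of the Hodge bundle on $Z$, functorial in $A[p]$ (\cite[\S4]{Oo}, \cite{Bo}).

Suppose that $r=\dim Z>0$. Let $\bar Z$ be the normalization of the minimal compactification \cite[Ch.~V]{FC} in the function fields of the $r$-dimensional components of $Z$. Let $\cV$ be the finite set of valuations given by the boundary divisors of $\bar Z$. These are precisely the discrete valuations at which $A$ has bad reduction and the moduli point of the abelian part of the reduction has transcendence degree $r-1$. The Hodge bundle is ample on $\bar Z$, so $\nu(s)\ne0$ for some $\nu\in\cV$.

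For such a $\nu$, let $n_\nu\ne0$ be the logarithm of a generator of the $\ell$-adic monodromy. Let $b$ be maximal with $n_\nu\in\ell^b\End(T_\ell A)$, and put
\[
\beta(\nu)=b-\operatorname{ord}_\ell\nu(s).
\]
A finite extension of the valued field multiplies both $n_\nu$ and $\nu(s)$ by the ramification index, so it does not change $\beta(\nu)$.

Now apply the correspondence given by $g\in G(\bQ_\ell)$. It takes $\nu$ to a valuation $\nu'$, and replaces $A$ by an abelian variety isogenous to it by an $\ell$-power isogeny, with Tate module $gT_\ell A$. The abelian parts are isogenous, so $\nu'\in\cV$. The isogeny is \'etale on the semi-abelian models, so the order of $s$ is unchanged. But the conjugates of the non-zero nilpotent element $n_\nu\in\operatorname{Lie}G(\bQ_\ell)$ are unbounded. So $\beta$ takes infinitely many values on the finite set $\cV$, a contradiction.

Thus $Z$ is finite. Choose a finite field over which its points, and all homomorphisms between their abelian varieties, are defined. The Frobenius of a point $z\in Z$ then stabilizes all the lattices $gT_\ell A_z$. It lies in a bounded normal subgroup of $G(\bQ_\ell)$, hence in the centre. So it is a scalar, and $A_z$ is supersingular.
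\end{proof}

\section{Good reduction}

\subsection{Neighbours}
Let $\Lambda$ be an even self-dual lattice over $R=\bZ$, $\bZ_p$, $W$ or $A_{\inf}$. Let $\ell$ be a prime, equal to $p$ in the last three cases, and let $\bar b\in\Lambda/\ell\Lambda$ be a unimodular vector with $Q(\bar b)=0$. It has a lift $b$ with $Q(b)\in\ell^2R$. The \emph{neighbour}
\[
\Lambda_{\bar b}=\{x\in\Lambda\mid\langle x,b\rangle\in\ell R\}+R\cdot b/\ell
\]
is even and self-dual. It does not depend on $b$, and its formation commutes with base change.

Two even unimodular $\bZ$-lattices $M,M'$ with $M[\frac1\ell]=M'[\frac1\ell]$ are joined by a chain of neighbours. Indeed, if $x\in M'\setminus M$ and $\ell x\in M$, then $M_{\ell x}$ contains $M\cap M'$ and $x$.

\begin{lemma}\label{lem:neighbour}
Let $\fX$ be a projective K3 surface over $\cO$, with special fibre $X$ and Hodge lattice $M$. Let $\ell$ be any prime. Let $\alpha\in\rH^2_\fl(\fX,\mu_\ell)$ be non-zero on $X$, with generic fibre a non-zero isotropic $\bar b\in M/\ell M$. Suppose that $\fX$ has a polarization that is orthogonal to no non-zero $\eta\in\Pic X$ with $\eta^2\ge-2\ell^4$. Then the K3 surface with Hodge lattice $M_{\bar b}$ has a smooth projective model over $\cO$.
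\end{lemma}

\begin{proof}
Consider torsion-free twisted sheaves on the $\mu_\ell$-gerbe $\alpha$ with rational Mukai vector $(\ell,0,0)$.

We claim that on $X$ such a sheaf is slope stable if it is slope semistable. Otherwise it has stable Jordan--H\"older factors of slope $0$, with Mukai vectors $v_i=(r_i,c_i,s_i)$ and $r_i<\ell$. They are simple, so $v_i^2\ge-2$. As $\sum s_i=0$ we get
\[
\sum c_i^2/r_i=\sum v_i^2/r_i\ge-2\ell .
\]
All $c_i^2$ are non-positive by the Hodge index theorem, so $c_1^2\ge-2\ell^2$. The $\ell$-th power of the determinant of the first factor descends to $\eta=\ell c_1\in\Pic X$. Its class in $\rH^2_\fl(X,\mu_\ell)$ is $\pm r_1\alpha\ne0$. This contradicts the choice of polarization. The same argument applies to the generic fibre.

Over $\bC$, the Mukai vector for the $B$-field $b/\ell$ is $v=(\ell,b,Q(b)/\ell)$, which is primitive and isotropic. By \cite[Thms.~3.16, 3.19]{Yo} the moduli space of stable sheaves is a K3 surface with Hodge lattice $v^\perp/\bZ v$. Multiplication by $\exp(-b/\ell)$ identifies this lattice with $M_{\bar b}$.

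Regard twisted sheaves as modules over an Azumaya algebra on $\fX$. The stable ones have a quasi-projective relative moduli scheme \cite[Thm.~1.1]{La}. Take the closure in it of the K3 surface just found. The closure is flat, and it is proper by Langton's theorem \cite[\S5]{La} and the claim. At each point of its special fibre the tangent space is contained in $\Ext^1$ of a stable sheaf with itself, which has dimension $v^2+2=2$. So the closure is smooth.
\end{proof}

\subsection{Supersingular surfaces}

\begin{proposition}\label{prop:ss}
Every pair $(N,H)$ satisfying \textup{(S1)} and \textup{(S2)} is isomorphic to $(\Pic X,\rH^2_\crys(X/W))$ for a K3 surface $X$ over $k$.
\end{proposition}

\begin{proof}
We use induction on the discriminant of $N$. Write $\Phi=1\otimes\sigma$. Recall that there is no even unimodular lattice of signature $(1,21)$.

\medskip\noindent\emph{$N$ is a maximal even lattice.}
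In every characteristic there is a K3 surface $X$ whose Picard lattice has rank $22$ and discriminant $-p^2$ \cite{Og1,DK}. This lattice is maximal. By Hasse--Minkowski and Hilbert reciprocity, (S1) determines $N\otimes\bQ$. So $N$ is in the genus of $\Pic X$. At $p$ it is the sum of nine hyperbolic planes and the maximal order of the quaternion division algebra. Hence $N^\vee/N$ is an anisotropic plane over $\bF_p$, and $H$ corresponds to one of its two isotropic lines over $k$. By \cite[Thm.~1.14.2]{Ni} we have $N\cong\Pic X$, and some isometry of $N$ exchanges the two lines. This settles the case.

\medskip\noindent\emph{Passing to a larger lattice.}
Otherwise, choose $n\in N\otimes\bQ$ with $n\notin N$ and $pn\in N$, such that $N+\bZ n$ is even. Then $pn$ is primitive in $H$. Put
\[
H_0=\{x\in H\mid\langle x,n\rangle\in W\},\qquad H'=H_0+Wn,\qquad H_1=H\cap\Phi^{-1}H .
\]
Both $H_0$ and $H_1$ have colength $1$ in $H$. The only even self-dual lattices containing $H_0$ are $H$ and $H'$. If $H_1=H_0$, then $\Phi^{-1}H=H'$ and $n=\Phi n\in H$, which is false. So there is $x\in H_1$ with $\langle x,pn\rangle=1$.

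The lattice $H'\cap\Phi^{-1}H'$ contains $(H_0\cap H_1)+Wn$, so it has colength at most $1$ in $H'$. Let $N'\supset N+\bZ n$ agree with $N$ away from $p$, and with $H'\cap(N\otimes\bQ_p)$ at $p$. If $\Phi H'=H'$, then $N'$ is unimodular, which is impossible. So $(N',H')$ satisfies (S1) and (S2), and by induction it comes from a surface $X'$.

The element $\Phi x-x$ of $H$ is orthogonal to $n$, so it lies in $H'$. Therefore $b_0=px$ is a primitive element of $H'$ with
\[
\Phi b_0-b_0\in pH',\qquad H'_{b_0}=H .
\]

\medskip\noindent\emph{Returning to $H$.}
The flat cohomology of $\mu_p$ is the fibre of $\Phi-1$ on the first step of the Nygaard filtration modulo $p$ \cite[Prop.~7.17]{BMS2}. So $b_0$ modulo $p$ is the crystalline realization of a non-zero class $\alpha\in\rH^2_\fl(X',\mu_p)$. Choose a polarization of $X'$ as in Lemma~\ref{lem:neighbour}; this is possible because the excluded walls are locally finite. By \cite[Thm.~1.1]{Br}, the surface $X'$ lifts to some $\fX'$ over $\cO$ together with $\alpha$ and this polarization. Let $M$ be the Hodge lattice of $\fX'$.

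Let $C$ be the completion of $\bar K$, and let $\fM$ be the $A_{\inf}$-cohomology of $\fX'$ in degree $2$, twisted by $1$. This is the free module attached to $M\otimes\bZ_p$, and
\[
\fM\otimes W(C^\flat)=M\otimes W(C^\flat),\qquad\fM\otimes W=H'
\]
by \cite{BMS1}. The class $\alpha$ has a realization $\tilde b\in\fM/p\fM$, which specializes to $b_0$ and to the generic fibre $\bar b\in M/pM$ of $\alpha$; see \cite{BMS2} and \cite[\S\S7--8]{BL}. Since $b_0$ is primitive, $\tilde b$ is unimodular and $\bar b\neq0$. The element $Q(\tilde b)=Q(\bar b)$ lies in $\bF_p$ and specializes to $Q(b_0)=0$, so it vanishes.

By Lemma~\ref{lem:neighbour}, the surface with Hodge lattice $M_{\bar b}$ has good reduction $X$. As $A_{\inf}=A_{\inf}[\frac1p]\cap W(C^\flat)$, its $A_{\inf}$-cohomology is
\[
\fM[\tfrac1p]\cap\big(M_{\bar b}\otimes W(C^\flat)\big)=\fM_{\tilde b}.
\]
So its crystalline cohomology is $H'_{b_0}=H$. The rational Hodge isometry between $M_{\bar b}$ and $M$ is algebraic \cite{Bu}, and its specialization identifies $\Pic X\otimes\bQ$ with $N\otimes\bQ$. The $\ell$-adic lattices for $\ell\neq p$ are unchanged. Hence $\Pic X=N$.
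\end{proof}

\begin{lemma}\label{lem:ssgood}
Every supersingular $x\in\cZ(k)$ is in the image of $\kappa$.
\end{lemma}

\begin{proof}
Let $N$ be the set of elements of $N_x$ lying in $M_x^p$ and in $H_x$. By (P3), the pair $(N,H_x)$ satisfies (S1) and (S2), so it comes from a surface $X$. The map $-1$ and the reflections in $(-2)$-classes preserve $H_x$, so we may assume that $\xi$ is nef on $X$. By (d) there is an integral isogeny $\kappa(X,\xi)\to x$, and Proposition~\ref{prop:torelli} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The data of a supersingular surface satisfy (S1)--(S3), by the Tate conjecture and Lemma~\ref{lem:descent}. Given a quadruple, Proposition~\ref{prop:ss} gives a surface $X$ over $k$, and as above we may take its ample cone to be $\cK$. Choose a primitive $\xi\in\cK\cap N$ fixed by $F/q$. By (d) and Lemma~\ref{lem:descent}, the surface descends to $\bF_q$ with Frobenius $F/q$. Again by (d), an isomorphism of quadruples is an integral isogeny. So the functor is fully faithful by Proposition~\ref{prop:torelli} and Lemma~\ref{lem:descent}.
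\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
We prove the theorem for every Hodge lattice $M$ with a split $L$-structure. A primitive $\xi\in N$ of positive square gives a point $y\in\cZ^+(\bar K)$. It extends to $\cO$ because $A_y$ has complex multiplication. By Lemma~\ref{lem:crystal}, its reduction $x$ lies in $\cZ$. Over a large finite field, the Frobenius of $x$ acts on $T$ through an element of $L$ with non-zero valuation at $w$. So $T$ contains no Tate classes, and $N_x=N_\bQ$.

Suppose that $Y$ has a smooth proper quasi-polarized model, with special fibre $X$. By Proposition~\ref{prop:period} and Lemma~\ref{lem:crystal}, $X$ has height $h$ and $\Pic X=N$. So the model is projective. The two ample cones are chambers of $N$ with a common element, so they are equal. In particular, the model has a polarization as in Lemma~\ref{lem:neighbour}. It remains to show that a model exists. If it does, we call $M$ \emph{good}.

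\medskip\noindent\emph{Changing the lattice at $\ell\ne p$.}
Classes in $M/\ell M$ extend to a model, by smooth and proper base change. So by Lemma~\ref{lem:neighbour}, if $M$ is good, then so is every even unimodular $M'$ with $M'[\frac1\ell]=M[\frac1\ell]$.

\medskip\noindent\emph{The case $p^2\nmid Q(\xi)$.}
By Proposition~\ref{prop:hecke}, the closure of the $\ell$-adic Hecke orbit of $x$ contains a supersingular point. This point is in the image of $\kappa$ by Lemma~\ref{lem:ssgood}. The image is open, so it contains the reduction of a Hecke translate $y'$ of $y$. By Proposition~\ref{prop:period}, $M_{y'}$ is good. It agrees with $M$ away from $\ell$, so $M$ is good.

\medskip\noindent\emph{The general case.}
Suppose that $p^2\mid Q(\xi)$, and let $M'$ be the $p$-neighbour $M_\xi$. As $\xi\in M^0$, it is again split. It contains the primitive vector $\xi/p$, so by induction it is good. Let $\fX'$ be a model, with special fibre $X'$. We have $M=M'_{\bar b}$ for an isotropic $\bar b\in M'^0/pM'^0$. By Lemma~\ref{lem:neighbour} it suffices to extend $\bar b$ to a class on $\fX'$ that is non-zero on $X'$.

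Let $\Psi$ be the enlarged formal Brauer group of $\fX'$ \cite[\S IV.1]{AM}. It is a $p$-divisible group of height $22-h$ with $\Psi[p](\cO)=\rH^2_\fl(\fX',\mu_p)$. Its connected part has height $h$, and accounts for the classes that vanish on $X'$. Restriction to the generic fibre embeds $T_p\Psi$ as a primitive sublattice of $M'\otimes\bZ_p$. This is \cite[Thm.~2.1]{Ta}, whose proof uses the assumption $h=1$ only through these properties of $\Psi$.

The representation $M'^+[\frac1p]$ is irreducible and has a Hodge--Tate weight that does not occur in a Tate module. So $T_p\Psi=M'^-\oplus M'^0$. The connected part has no unramified quotient, so its Tate module is $M'^-$. Hence $\bar b$ extends as required. \qed

\section{The functor $(M,F,\cK)\mapsto X$}

\subsection{Construction}\label{sec:construction}
Let $(M,F,\cK)$ be a triple, and let $X$ be the special fibre given by Theorem~\ref{thm:C}. The model is unique by \cite[Thm.~2]{MM}. Choose a primitive $\xi\in\cK\cap N$ fixed by $F/q$, and put $x=\kappa(X,\xi)$.

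The Hodge isometry $F/q$ is an isogeny $x\to x$ preserving $M^p_x$ and $M^0$. The norm of $\pi$ from $L_w$ to $\bQ_p$ has valuation $a$, so $\pi H^+=\Phi^aH^+$ by Lemma~\ref{lem:crystal}. By duality the same holds for $H^-$. So Lemma~\ref{lem:descent} gives a model $X(M)$ of $X$ over $\bF_q$ with Frobenius $F/q$. It does not depend on $\xi$.

\subsection{Endomorphisms and lifts}\label{sec:type}
Now let $X_0$ be any K3 surface of finite height $h$ over $\bF_q$. Put $X=X_{0,k}$ and $x=\kappa(X,\xi)$, with $\xi$ primitive, ample and fixed by Frobenius. Write $T_x$ for the orthogonal complement of $N_x$ in $V_x$, and $T_\ell$ for its $\ell$-adic component.

Frobenius generates a CM field $E\subset\End T_x$. It has positive valuation at a single place $v$, and $T_\ell$ is free of rank $e=h/[E_v:\bQ_p]$ over $E\otimes\bQ_\ell$ \cite[Thm.~1]{Ta2}. The crystal $H_x$ is the direct sum of its parts $H^-,H^0,H^+$ of negative, zero and positive slope. The ring $\cO_v$ acts on the line $\ker(\Phi\mid H^+/pH^+)$ by a character.

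There is a unique $\pi\in\Pi$ such that sending Frobenius to $\pi$ identifies $E$ with $\bQ(\pi)$ and this character with the reduction map. We call $\pi$ the \emph{type} of $X_0$. By Lemma~\ref{lem:crystal}, a triple of type $\pi$ gives a surface of type $\pi$.

We use the main result of Ito, Ito and Koshikawa \cite[\S1.3]{IIK}. In our language, and after dividing their group by the scalars, it reads as follows.
\begin{enumerate}
\item[(P4)] The isogenies $x\to x$ of determinant $1$ are the rational points of a reductive group $I$ over $\bQ$ with $I(\bR)$ compact. For $\ell\neq p$, the group $I_{\bQ_\ell}$ is the centralizer in $\SO(P\otimes\bQ_\ell)$ of a sufficiently divisible power of Frobenius. For every maximal torus of $I$ there is a lift of $(X,\xi)$ on which its rational points act by Hodge isometries.
\end{enumerate}

\begin{lemma}\label{lem:lift}
The isogenies $x\to x$ that are trivial on $N_x$ and $E$-linear on $T_x$ span a central simple $E$-algebra $D_x$ of degree $e$ acting on $T_x$. Adjunction is a positive involution of $D_x$.

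Let $j\colon L\to D_x$ be an $E$-embedding compatible with the involutions. Then there is a point $y_1\in\cZ(\cO)$ with an $L$-structure on $M_{y_1}$, and an isogeny from its reduction $x_1$ to $x$ carrying the action of $L$ to $j$.
\end{lemma}

\begin{proof}
These isogenies are the rational points of a subgroup $J\subset I$, and $J_{\bQ_\ell}$ is the unitary group of $T_\ell$. By (c), $J(\bQ)$ contains the Frobenius of $T_x$.

Every element of $J(\bQ)$ lies in a maximal torus. By (P4) its trace is therefore rational, and the same in all realizations. The group $J(\bQ)$ is Zariski dense and $J$ is reductive. So the kernel of each realization of the group algebra is the radical of this one rational trace form. It follows that $D_x$ acts faithfully on each realization, and that $D_x\otimes\bQ_\ell=\End_E T_\ell$. Comparing dimensions shows that $J$ is the unitary group of $D_x$. As $J(\bR)$ is compact, the involution is positive.

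Apply (P4) to a maximal torus containing the elements of norm $1$ in $j(L)$. We get a lift $y$ with $M_y\otimes\bQ=N_\bQ\oplus T$, where $L$ acts on the $L$-line $T$ by Hodge endomorphisms. The part of positive slope in $H_x[\frac1p]$ comes from $T_w$. So the Hodge line lies in $T$, and $L$ acts on it through an embedding inducing $w$. Some $\tau\in\cW$ takes this embedding to the inclusion. Take $y_1=\tau y$ and the isogeny $\theta_\tau^{-1}$.
\end{proof}

\subsection{Isogenies are twisted maps}

\begin{proposition}\label{prop:twisted}
Let $y,y'\in\cZ(\cO)$ have reductions $x,x'$, and let $M_y,M_{y'}$ have $L$-structures.
\begin{enumerate}
\item Every isogeny $x\to x'$ that is $E$-linear on $T$ is a pair $(g_N,g_T)$, where $g_N\colon N_\bQ\to N'_\bQ$ is an isometry and $g_T$ is a twisted isometry.
\item If $y$ comes from a triple as in \S\ref{sec:construction}, then every such pair preserving $\xi$ is an isogeny.
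\item If both $L$-structures are split, then such an isogeny is integral if and only if it satisfies conditions \textup{(3)} and \textup{(4)} in the definition of a morphism.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) An isogeny maps $N_x=N_\bQ$ to $N_{x'}=N'_\bQ$, so the issue is $g_T$. We will realize it as a map between factors of the Kuga--Satake varieties.

Let $\Omega$ be a Galois number field containing $L$. We work with abelian varieties up to isogeny, and with Hodge structures, with coefficients in $\Omega$. Write $T\otimes\Omega=\bigoplus_\varphi T_\varphi$ according to the embeddings $\varphi\colon E\to\Omega$. Choose a set $\Theta$ of representatives for the embeddings modulo conjugation, and fix $\varphi\in\Theta$. Let $B\subset\rH_1(A_y)\otimes\Omega$ be the subspace killed by the isotropic space $\bigoplus_{\psi\notin\Theta}T_\psi$. Then $B$ and $T_\varphi B\cong T_\varphi\otimes B$ are Hodge substructures, hence direct factors of $A_y\otimes\Omega$.

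After any embedding $\Omega\to\bC$, the isotropic space contains exactly one of the lines $T^{1,-1}$ and $T^{-1,1}$. The kernels of these lines on $\rH_1(A_y,\bC)$ are its two Hodge components. So $B$ becomes pure, of a Hodge type that depends only on the embedding. The same description holds for the spaces $B'$ and $B^\tau$ attached to $y'$ and to $\tau y$, for $\tau\in\cW_E$. Hence all $\Omega$-linear maps between these spaces are Hodge morphisms. Homomorphisms of abelian varieties inject into $\ell$-adic homology after tensoring with $\bQ_\ell$. Counting dimensions, we see that every homomorphism between the reductions of these factors is a Hodge morphism.

The quasi-isogeny $\tilde g$ therefore restricts to a Hodge isomorphism $b\colon B\to B'$. On the reduction of $T_\varphi\otimes B$ it restricts to $g_\varphi\otimes b$.

Let $t=u(f_\tau\,\cdot)$. By Lemma~\ref{lem:tate} we have $t=(u\alpha_\tau^{-1})\circ\theta_\tau$ on \'etale realizations. Here $u\alpha_\tau^{-1}\colon T(\tau y)\to T'$ is a Hodge morphism, because $L$ acts on the Hodge line of $\tau y$ through $\tau$ and $u$ is $\tau$-semilinear. The relative Frobenius of $A_x$ restricts to a Hodge isomorphism $b_\tau\colon B\to B^\tau$, and to $\theta_\tau\otimes b_\tau$ on $T_\varphi\otimes B$. Composing with the Hodge morphism $(u\alpha_\tau^{-1})_\varphi\otimes bb_\tau^{-1}$ shows that $t_\varphi\otimes b$ is a homomorphism between the reductions of $T_\varphi\otimes B$ and $T'_\varphi\otimes B'$.

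By linearity this holds for every twisted map $t$. In particular, twisted maps have crystalline realizations, compatible with composition. On the $\Phi$-invariants, where $\theta_\tau=\tau$, these are given by the defining formula.

Let $t_i$ be an $E$-basis of the twisted maps. On $T\otimes\bQ_\ell$ write $g=\sum z_it_i$ with $z_i\in E\otimes\bQ_\ell$. Then $g_\varphi\otimes b=\sum\varphi(z_i)\,t_{i,\varphi}\otimes b$ is a relation between homomorphisms of abelian varieties, and the $t_{i,\varphi}\otimes b$ are independent over $\Omega$. So $\varphi(z_i)\in\Omega$, whence $z_i\in E$. The relation then holds in all realizations, and $g_T=\sum z_it_i$.

(2) By (1), $D_x$ is contained in the algebra $D$ of twisted endomorphisms of $T$. The two have the same dimension, so they are equal. Given $g=(g_N,g_T)$, apply Lemma~\ref{lem:lift} to the embedding $z\mapsto g_T^{-1}zg_T$ of $L$. We get $y_1$ and an isogeny $\gamma\colon x_1\to x$. By (1), $g_T\gamma_T$ is a twisted map. It is $L$-linear, so it is rational by Lemma~\ref{lem:twisted}. Hence $g\gamma$ is a rational Hodge isometry from $M_{y_1}$ to $M_{y'}$. It is an isogeny by (a), and so is $g$.

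(3) By Lemma~\ref{lem:crystal} and duality, we must show that $gH^+=H'^+$ is equivalent to the condition on $\det g_T$. Both lattices are $\Phi$-stable, so they are equal if and only if their relative index is zero.

Write $g_T=u\delta$ with $u$ an $L$-linear isomorphism and $\delta\in D$. The index of $uH^+=\bD(uM^+)$ relative to $H'^+$ is that of $uM^+$ relative to $M'^+$. The space $H^+[\frac1p]$ is free of rank $e$ over $E_v\otimes K$, so $\delta$ has determinant $\Nm_{E_v/\bQ_p}\Nrd(\delta)$ on it. So the index of $gH^+$ relative to $H'^+$ equals that of $\det(g_T)\bigwedge^eM^+$ relative to $\bigwedge^eM'^+$.
\end{proof}

\subsection{Full faithfulness}
Surfaces of different types are not isomorphic, so consider two triples of the same type. Choose $\xi$ for the first as in \S\ref{sec:construction}.

Let $g$ be a morphism of triples, and put $\xi'=g_N\xi$. By Proposition~\ref{prop:twisted}, $g$ is an integral isogeny. By Proposition~\ref{prop:torelli} and Lemma~\ref{lem:descent}, it is induced by a unique isomorphism $X(M)\to X(M')$. Morphisms on both sides are determined by their $\ell$-adic realizations, so this defines a faithful functor.

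Conversely, an isomorphism $X(M)\to X(M')$ induces an integral isogeny that commutes with $F$ and respects the ample cones. By Proposition~\ref{prop:twisted}, this isogeny is a morphism of triples. So the functor is full.

\section{Essential surjectivity}

Let $X_0$ be a K3 surface of type $\pi$ over $\bF_q$, with the notation of \S\ref{sec:type}.

\subsection{Embedding the auxiliary field}

\begin{lemma}\label{lem:embed}
There is an $E$-embedding $j\colon L\to D_x$, compatible with the involutions, such that $\cO_w$ acts on $\ker(\Phi\mid H^+/pH^+)$ through the reduction map.
\end{lemma}

\begin{proof}
Embeddings of a field with involution into a central simple algebra with unitary involution satisfy the local--global principle \cite[Thm.~4.1]{PR}. So we construct an embedding at each place $u$ of $E_0$. At the real places both involutions are positive, and there is nothing to prove.

Suppose that $u$ splits in $E$. Then we only need an embedding of algebras. At $v_0$ it exists because $[L_w:E_v]=e$. At any other such $u$, the algebra $D_x$ acts on a free module $T_u$ of rank $e$, so it is split. For $u\nmid p$ this module is a component of some $T_\ell$. For $u\mid p$ it is a component of the $\Phi$-invariants of the crystalline realization.

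Suppose that $u$ is finite and does not split in $E$. We must show that the hermitian space $T_u$ is the trace form of a hermitian line over $L\otimes E_{0,u}$. Hermitian spaces over $E_u$ are classified by their dimension and their discriminant, which takes two values. If the completions of $L_0$ above $u$ do not contain $E_u$, then by local class field theory both values occur for trace forms.

Otherwise $e$ is even, the trace forms are hyperbolic, and $u\notin\Sigma$. Let $\ell$ be the prime below $u$. By the definition of $\Sigma$, the field $E$ is unramified at $\ell$, we have $\bZ_\ell[\pi]=\cO_E\otimes\bZ_\ell$, and the characteristic polynomials of Frobenius on $N_x$ and $T_\ell$ are coprime modulo $\ell$. So $T_\ell\cap\rH^2_\et(X,\bZ_\ell(1))$ is a self-dual hermitian lattice. Hence $T_u$ is hyperbolic too.

This gives an embedding $j$. By the definition of the type, the resulting character of $\cO_w$ agrees with the reduction map on $\cO_v$. Composing $j$ with a suitable element of $\Gal(L/E)=\Gal(L_w/E_v)$ makes them agree on $\cO_w$.
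\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Only essential surjectivity remains. Apply Lemma~\ref{lem:lift} to the embedding of Lemma~\ref{lem:embed}. We get a rational Hodge structure $V=M_{y_1}\otimes\bQ=N_\bQ\oplus T$, with an $L$-action on $T$, and an $L$-linear isogeny $\gamma\colon x_1\to x$. It identifies the realizations of $V$ with $V_x$, and $N_\bQ$ with $\Pic X\otimes\bQ$.

We define a lattice $M\subset V$ by its completions. For $\ell\neq p$ we take $\rH^2_\et(X,\bZ_\ell(1))$. At $p$ we take $M^-\oplus M^0\oplus M^+$, where
\begin{enumerate}
\item $M^0$ is the lattice of $\Phi$-invariants in $H^0$;
\item $M^+$ is the $\cO_w$-lattice in $T_w$ with $\bD(M^+)=H^+$, which exists by Lemmas~\ref{lem:crystal} and \ref{lem:embed};
\item $M^-$ is the dual of $M^+$.
\end{enumerate}
Then $M$ is even and unimodular, and $M\cap N_\bQ=\Pic X$.

Let $\cK$ be the ample cone of $X$. Let $F/q$ act as the geometric Frobenius on $N_\bQ$, and as $\pi$ on $T$. It preserves $M^0$ and the $\ell$-adic lattices. Since $q\pi$ is integral at $w$ and $\bar w$, the map $F$ preserves $M$. Condition (M3) holds because $V$ is the Hodge structure of a K3 surface. So $(M,F,\cK)$ is a triple of type $\pi$.

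The identity $M\otimes\bQ=V$ followed by $\gamma$ is an isogeny $\kappa(X(M)_k,\xi)\to x$. It is integral by construction, and it commutes with Frobenius. By Proposition~\ref{prop:torelli} and Lemma~\ref{lem:descent}, it comes from an isomorphism $X(M)\cong X_0$ over $\bF_q$. \qed

\end{document}
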